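# Mapping class group orbit closures and invariant measures on character varieties in large genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Σ be a surface of genus g ≥ 11r², with any number of boundary components. We determine the Zariski closure of the mapping class group orbit of every semisimple representation π₁(Σ) → GL_r(ℂ). For unitary representations we determine all orbit closures and all ergodic invariant probability measures. In particular, an SU(r)-representation has dense orbit if and only if it has dense image. This answers Goldman's orbit closure problem in large genus.

## 1. Introduction

### 1.1. The problem and previous results

The mapping class group acts ergodically on each component of the character variety of a connected compact Lie group when g ≥ 2 (Goldman [G2], Pickrell–Xia [PiX]). This describes almost every orbit. Goldman [G3, Problem 2.7] asked for necessary and sufficient conditions for a given orbit to be dense. The best previous results known to me are the following.

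* **Orbit closures.** Previte–Xia [PrX] solved the problem for SU(2), and Bouilly–Faraco [BF] for tori. Golsefidy–Tamam [GT] treated orbit closures for SL₂. Bouilly–Faraco–Maret [BFM] treated the compact Deroin–Tholozan components for PSL₂(ℝ).
* **Finite orbits in higher rank.** Landesman–Litt [LL] proved the theorem below, which they describe as a partial answer to Goldman's problem.
* **Invariant measures.** These have been classified for four-holed spheres in rank two [CDM1] and for Deroin–Tholozan components [BM]. Bouilly–Maret [BM] note that the problem appears to be open even for SU(2).
* **Free groups.** Cantat–Dupont–Martin-Baillon [CDM2] classified orbit closures and invariant measures for Aut(F_n) acting on Hom(F_n,K), with K compact and n large. They use Nielsen moves, most of which are not mapping classes.

**Theorem LL** ([LL, Theorem 1.2.1]). *Consider a rank r complex representation of the fundamental group of a genus g surface with any number of punctures. If its conjugacy class has finite mapping class group orbit and r < √(g+1), then it has finite image.*

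We use this theorem as an input. It says that certain orbits are infinite. We show that they are as large as they can be.

### 1.2. Results

Let Σ be compact and oriented, of genus g, with n ≥ 0 boundary components and an interior base point. Write

$$\pi=\pi_1(\Sigma)=\Big\langle a_1,b_1,\dots,a_g,b_g,c_1,\dots,c_n\ \Big|\ \prod_i[a_i,b_i]\prod_j c_j\Big\rangle,\qquad [a,b]=aba^{-1}b^{-1}.$$

Let Γ ≤ Aut(π) be the group induced by orientation-preserving homeomorphisms fixing the base point and the boundary. It contains Inn(π), and it acts on conjugacy classes of representations as the pure mapping class group.

A *twist* is a Dehn twist about a nonseparating simple closed curve missing the base point. Call Λ ≤ Γ *large* if it contains Inn(π) and a positive power of every twist. The preimage of any finite-index subgroup of the mapping class group is large.

Let H ⊂ GL_r(ℂ) be a reductive algebraic group or a compact group, possibly disconnected. Given ρ₀: π → H, put

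$$R_H=\{\rho\in\operatorname{Hom}(\pi,H):\ \rho(c_j)\text{ is }H\text{-conjugate to }\rho_0(c_j)\text{ for all }j\}.$$

Let $R_H^*$ be the open subset on which ρ(π) and H have the same linear span in M_r(ℂ). It is smooth by Lemma 5.

For compact K, the group K/Z(K) acts freely on $R_K^*$. The quotient carries the Γ-invariant Atiyah–Bott–Goldman symplectic form [GHJW]. We call the K-invariant lift of its volume the *Liouville measure*.

**Throughout, r ≥ 2, g ≥ 11r², n is arbitrary, and Λ is large.**

**Theorem A.** *Let ρ₀: π → GL_r(ℂ) be semisimple, and let H be the Zariski closure of its image. Let Z be the unique irreducible component of R_H containing ρ₀. Then the Zariski closure of Λρ₀ in R_H is ΛZ.*

**Theorem B.** *For ρ₀: π → U(r), let K be the closure of its image, and let M be the connected component of $R_K^*$ containing ρ₀.*

1. *The closure of Λρ₀ is $\Lambda\overline M$.*
2. *Every ergodic Λ-invariant Borel probability measure on Hom(π,U(r)) is the normalized Liouville measure on ΛM, for some ρ₀.*

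The unions ΛZ and ΛM are finite. Every compact Lie group embeds in some U(r), so Theorem B covers all compact Lie groups.

**Corollary C.**

1. *Fix any boundary conjugacy classes in SU(r). A point of the relative character variety has dense Λ-orbit if and only if the representation has dense image in SU(r). Any invariant probability measure carried by these points is the normalized symplectic volume.*
2. *If n = 0, every Zariski-dense representation into SL_r(ℂ) has Zariski-dense Λ-orbit in the character variety.*
3. *If n = 0, every Λ-invariant irreducible closed subvariety of the GL_r(ℂ)-character variety is the closure of the image of an irreducible component of Hom(π,H), for some reductive H ⊂ GL_r(ℂ).*
4. *A semisimple representation π → GL_r(ℂ) that sends every nonseparating simple loop to an element of finite order has finite image.*

Part (4) is a higher-rank version, in large genus, of the rank two theorem of Patel–Shankar–Whang [PSW].

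Some bound on g in terms of r is necessary, since there are irreducible representations of large rank with infinite image and finite orbit (see [LL]). The bound 11r² is not claimed to be optimal. Smaller genus and non-semisimple representations are not treated here.

### 1.3. Method

Our setting resembles that of Nie's quasi-Poisson Goldman formula [N]; see also [MT, LS]. There one puts the base point on the boundary, keeps the holonomies of based paths instead of their conjugacy classes, and splits the surface along arcs issuing from the base point. The bracket of two holonomy functions is then a sum of local intersection terms.

We use a similar splitting and the special case (2) of the intersection formula, in which one function is a class function. After a splitting, based simple loops in different pieces can be multiplied and conjugated while remaining simple. We show that this forces linear spans built from simple loops to become invariant subspaces in large genus (§2). The intersection formula turns this into a statement about the tangent space of an invariant variety (§§3–4).

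Replacing Dehn twists by Hamiltonian flows follows Goldman [G2] and Goldman–Xia [GX]. Our spare handles are a surface analogue of the redundant generators of Gelander [Ge] and [CDM2].

## 2. Splitting off handles

Remove a small open disc from Σ, with the base point on its boundary, and call the result Σ°. Then F = π₁(Σ°) is free on the a_i, b_i, c_j. We regard representations and cocycles of π as defined on F.

### 2.1. Systems and frames

A *block* is either a *handle* (a,b) ∈ F², with ∂(a,b) = [a,b], or a *hole* c ∈ F, with ∂c = c. A *system* P is a finite sequence of blocks. Write ∂P for the ordered product of their boundaries and ⟨P⟩ for the group generated by their entries.

Write P ∼ P′ if the systems are related by the following moves and their inverses, applied to consecutive blocks.

* **(M1)** (a,b) → (ab,b), or (a,b) → (a,ba).
* **(M2)** (B,B′) → (B′, z⁻¹Bz), where z = ∂B′.
* **(M3)** ((a,b),(a′,b′)) → ((aa′,e),(ea′e⁻¹,b′e⁻¹)), where e = a′⁻¹ba′.
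* **(M4)** ((a,b),Q) → (aQa⁻¹,(a,z⁻¹b)), where Q is a system and z = ∂Q.

Direct multiplication shows that each move preserves ∂P and ⟨P⟩. By (M2), a block can be moved unchanged to any position. The blocks it passes are conjugated by its boundary or the inverse of its boundary. By (M1),

$$(a,b)\sim(b^{-1},bab^{-1})\quad\text{and}\quad(a,b)\sim(aba^{-1},a^{-1}).\tag{1}$$

A *frame* is a system equivalent to P₀ = ((a₁,b₁),…,(a_g,b_g),c₁,…,c_n). Its entries form a basis of F. After reordering by (M2), it is the image of P₀ under an automorphism fixing ∂P₀ and the conjugacy class of each c_j. By the Dehn–Nielsen–Baer theorem with boundary [ZVC, §5.7], this automorphism is induced by a homeomorphism of Σ° fixing the boundary.

Consequently, if (a,b) is a handle of a frame, then the automorphism a ↦ ab fixing all other entries induces a twist about the curve b. Every twist arises this way, up to inversion.

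### 2.2. A chain bound

**Lemma 1.** *Let G ⊂ GL_e(ℂ) be an algebraic group. Along any increasing chain of subgroups of G, the linear span increases strictly at most dim G + 2e − 2 times.*

*Proof.* Taking Zariski closures does not change spans, so assume the subgroups are closed. For a unital subalgebra A ⊂ M_e(ℂ) with A/rad A ≅ ∏ M_{n_i}(ℂ), put p(A) = ∑n_i and q(A) = ∑(n_i − 1). Then 1 ≤ p ≤ e and 0 ≤ q ≤ e − 1.

If A ⊂ A′, the Wedderburn–Malcev theorem gives nested semisimple complements A_s ⊂ A′_s to the radicals. The numbers p and q are the rank and semisimple rank of these complements as Lie algebras, so both are monotone. If both agree, the complements share a maximal diagonal subalgebra and have the same number of matrix blocks. Hence A_s = A′_s.

It now suffices to show the following. If G₁ ⊂ G₂ have the same dimension and their spans A ⊂ A′ satisfy A_s = A′_s, then A = A′.

The two groups have the same unipotent radical U. The ideal J of A′ generated by the elements u − 1, for u ∈ U, kills every composition factor of ℂ^e, so it is nilpotent. The quotient A′/J is semisimple because G₂/U is reductive. Thus J = rad A′ and A′ = A_s + J. Since U ⊂ A, we get J ⊂ (A∩J) + J². Iterating gives J ⊂ A. ∎

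### 2.3. Spare handles

Fix a finite-dimensional representation σ of F. Let ℓ bound the number of strict increases of span σ(Δ) along any increasing chain of subgroups Δ ≤ F.

Put Alg(P) = span σ(⟨P⟩). Call P *full* if Alg(P) = span σ(F). Fullness is preserved by the moves and by simultaneous conjugation by an element of F.

A handle (a,b) is *spare in P* if P ∼ ((a,b),Q) with Q full. Equivalently, by (M2), P ∼ (Q′,(a,b)) with Q′ full. Let S(P) be the set of first entries of spare handles. By (1), the set of second entries is S(P)⁻¹.

**Lemma 2.** *If P is full and has at least ℓ + 2 handles, then S(P) is nonempty and generates ⟨P⟩.*

*Proof.* Let G = ⟨S(P)⟩, which contains both entries of every spare handle. Let B be a block of P. We show that its entries lie in G.

Move B to the right end, so that P ∼ (B₁,…,B_s,B). At least ℓ + 1 of the B_i are handles. Hence some handle B_j = (a′,b′) satisfies σ(a′), σ(b′) ∈ Alg(B₁,…,B_{j−1}). Put Δ = ⟨a′,b′⟩ and move this handle to the right end:

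$$P\sim(Q,B',(a',b')),\qquad \sigma(\Delta)\subset\operatorname{Alg}(Q).$$

Here B′ is a conjugate of B by an element of Δ. The system (Q,B′) is full. It stays full if the entries of B′ are multiplied on either side by elements of Δ. In particular (a′,b′) is spare and Δ ⊂ G. It remains to show that the entries of B′ lie in G.

If B′ = (a,b), then (M3) gives

$$P\sim(Q,(aa',e),(ea'e^{-1},b'e^{-1})),\qquad e=a'^{-1}ba'.$$

The system (Q,(aa′,e)) is full, so the last handle is spare. Thus e ∈ G, and so b ∈ G. Replacing (a,b) by (a,ba) first gives ba ∈ G as well.

If B′ is a hole c, then (M2) and (M4) give P ∼ (Q, a′c′a′⁻¹, (a′,c′⁻¹b′)), where c′ is a Δ-conjugate of c. Again the last handle is spare, so c ∈ G. ∎

**Lemma 3.** *If P ∼ ((a,b),Q) with Q full, then S(P) contains S(Q), aS(Q) and aS(Q)a⁻¹.*

*Proof.* Let Q ∼ ((a′,b′),Q′) with Q′ full. Moves (M2), (M3) and (M4), respectively, produce systems equivalent to P whose first handles begin with a′, aa′ and aa′a⁻¹. In each case the remaining blocks include Q′ or aQ′a⁻¹, so they form a full system. ∎

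**Lemma 4 (stabilization).** *Let F act linearly on a space V of dimension k. Let V_x ⊂ V, for x ∈ F, be subspaces satisfying one of the two rules*

$$V_{yx}=yV_x\ \text{ for all }x,y,\qquad\text{or}\qquad V_{yxy^{-1}}=yV_x\ \text{ for all }x,y.$$

*Put V(P) = ∑_{x∈S(P)} V_x. Suppose P is full and has m ≥ ℓ + 2 + k handles. Then there is a full system Q with at least m − k handles such that S(Q) ⊂ S(P) and V(Q) is ⟨Q⟩-invariant.*

*Proof.* Start with Q = P. Whenever Q ∼ ((a,b),Q′) with Q′ full and V(Q′) ≠ V(Q), replace Q by Q′. By Lemma 3 this lowers dim V(Q), so it happens at most k times.

For the final Q, take any a ∈ S(Q) and write Q ∼ ((a,b),Q′) with Q′ full. Lemma 3 gives aV(Q) = aV(Q′) ⊂ V(Q). These elements a generate ⟨Q⟩ by Lemma 2. ∎

## 3. Twists and tangent spaces

Let H ⊂ GL_r(ℂ) be reductive, with Lie algebra 𝔥 of dimension d. If d = 0, then R_H is finite and the theorems are immediate. So assume 1 ≤ d ≤ r². The invariant form (X,Y) = tr(XY) is nondegenerate on 𝔥.

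Given ρ ∈ R_H and x ∈ F, we write

* Ad_x for Ad ρ(x), and 𝔥^x for its fixed space;
* 𝔱(x) ⊂ 𝔥^x for the Lie algebra of the Zariski closure of ⟨ρ(x)⟩.

The orthogonal complement of 𝔥^x is (1 − Ad_x)𝔥.

A tangent vector at ρ is a cocycle $v(x)=\dot\rho(x)\rho(x)^{-1}$, satisfying v(xy) = v(x) + Ad_x v(y). Let Z¹ be the space of cocycles π → 𝔥. Let $Z^1_{\rm par}$ be the subspace on which v(c_j) ∈ (1 − Ad_{c_j})𝔥 for all j.

The next two lemmas also hold for compact groups, with the same proofs over ℝ.

**Lemma 5.** *At ρ ∈ $R_H^*$, the space R_H is smooth with tangent space $Z^1_{\rm par}$. If ((a,b),Q) is a frame and ρ(⟨Q⟩) has the same span as H, then evaluation at b is a submersion R_H → H at ρ.*

*Proof.* In the coordinates of a frame, R_H = μ⁻¹(1). Here μ evaluates the boundary word on the product of H^{2g} and the prescribed conjugacy classes.

For a single hole c, the image of the right-trivialized differential is (1 − Ad_c)𝔥. For a single handle it is

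$$(1-\mathrm{Ad}_{aba^{-1}})\mathfrak h+\mathrm{Ad}_a(1-\mathrm{Ad}_{ba^{-1}b^{-1}})\mathfrak h=(\mathfrak h^a\cap\mathfrak h^b)^\perp .$$

By induction on the blocks, the image of dμ at any tuple is the orthogonal complement of the common fixed space of its entries. So μ has constant rank on the open set of tuples generating the algebra span H. This proves the first assertion.

Under the second hypothesis, the variables of Q already produce the whole image of dμ. Hence any variation of (a,b) extends to a vector in ker dμ. ∎

Let (a,b) be a handle of a frame and let X ∈ 𝔥^b. Replace ρ(a) by ρ(a)exp(tX) and keep the other entries. This is a path in R_H. Its derivative is the *twist cocycle* v_{b,X}, which equals Ad_a X on a and zero on the other entries. Up to an overall sign it is given by the crossing formula

$$v_{b,X}(x)=\sum_{q\in x\cap\gamma}\varepsilon_q X_q .\tag{2}$$

Here γ is the simple closed curve of the twist, and ε_q is the intersection sign. The vector X_q is the value at q of the flat section along γ defined by X, transported back to the base point along x.

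To check (2), note that both sides are cocycles, and that γ crosses a once and misses the other entries. This is the form the quasi-Poisson Goldman formula [N] takes when one function is a class function of a closed curve; compare [G1].

**Lemma 6.** *Consider a family of such pairs (b,X), possibly from different frames. Suppose that every u ∈ Z¹ with (X,u(b)) = 0 for all pairs in the family is a coboundary. Then the v_{b,X} and the coboundaries span $Z^1_{\rm par}$.*

*Proof.* The number (X,u(b)) is the value of u on the twisted cycle γ⊗X. So these cycles span H₁(Σ;𝔥). By (2), the Poincaré duality map

$$H_1(\Sigma;\mathfrak h)\cong H^1(\Sigma,\partial\Sigma;\mathfrak h)\to H^1(\Sigma;\mathfrak h)$$

sends γ⊗X to ±[v_{b,X}]. Its image consists of the classes that vanish on ∂Σ, which are the classes of $Z^1_{\rm par}$. ∎

A property holds at a *very general* point of an irreducible variety if it holds outside countably many proper closed subvarieties.

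**Lemma 7.** *Let Y ⊂ R_H be closed and irreducible. At a very general ρ ∈ Y,*

$$v(x)\in\mathfrak t(x)+(1-\mathrm{Ad}_x)\mathfrak h\qquad\text{for all }v\in T_\rho Y,\ x\in F.\tag{3}$$

*In particular, if v ↦ v(x) maps T_ρY onto 𝔥 at such a point, then 𝔱(x) = 𝔥^x.*

*Proof.* Reductive subgroups of H form countably many conjugacy classes, because this holds for closed subgroups of a compact Lie group. The Zariski closure of a cyclic subgroup has the form D×U, where D is diagonalizable and U is unipotent of dimension at most one. The centralizer of D is reductive and has finitely many unipotent classes. So these closures also form countably many conjugacy classes.

For each representative T and each x, consider the variety

$$\{(\rho,h,t)\in Y\times H\times T:\ \rho(x)=hth^{-1}\}.$$

Partition it into finitely many smooth pieces. By generic smoothness, the critical values of their projections to Y lie in a proper closed subvariety. Take a smooth point ρ of Y outside all these subvarieties.

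Given x, choose (h,t) and T so that ρ(x) = hth⁻¹ and hTh⁻¹ is the Zariski closure of ⟨ρ(x)⟩. Every v ∈ T_ρY lifts to a tangent vector at (ρ,h,t). Differentiating ρ(x) = hth⁻¹ gives (3). The last assertion follows because (1 − Ad_x)𝔥 has codimension dim 𝔥^x. ∎

### Detecting cocycles on spare loops

Given ρ ∈ $R_H^*$ and u, w ∈ Z¹, we apply §2 to the representation

$$\sigma(x)=\rho(x)\oplus\begin{pmatrix}\mathrm{Ad}_x&u(x)&w(x)\\0&1&0\\0&0&1\end{pmatrix}.\tag{4}$$

It has dimension r + d + 2, and its image lies in an algebraic group of dimension 3d. By Lemma 1 we may take ℓ = 5d + 2r + 2. Put m₀ = ℓ + 2 + 2r². The genus hypothesis gives

$$m_0+2d-1\le 9r^2+2r+3\le 11r^2\le g.\tag{5}$$

Decompose ℂ^r = ⊕V_i into irreducible H-modules. Say that a cocycle v is *trace-trivial at x* if $\operatorname{tr}_{V_i}(v(x)\rho(x))=0$ for all i. This holds whenever v(x) ∈ (1 − Ad_x)𝔥.

**Lemma 8.** *Let v be L∘u or L∘w, where L is an H-equivariant linear endomorphism of 𝔥. Let P be full for (4), with at least m₀ handles, and let α ∈ F. If v is trace-trivial at xα for every x ∈ S(P), then v is a coboundary.*

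*Proof.* Let ε² = 0, and define the representation τ(x) = (1 + εv(x))ρ(x). Apply Lemma 4 to the left action on V = M_r(ℂ[ε]), of dimension 2r², with V_x = ℂτ(x).

We obtain a full Q such that V(Q) is ⟨Q⟩-invariant. By Lemma 2 it contains τ(x) for some x ∈ ⟨Q⟩. Hence V(Q) is the algebra span τ(⟨Q⟩).

Let B_i be its image in End(V_i)[ε]. Since Q is full, B_i surjects onto End(V_i). Therefore B_i ∩ εEnd(V_i) is an End(V_i)-bimodule, so it is zero or all of εEnd(V_i).

Consider the linear functional sending y to the ε-coefficient of $\operatorname{tr}_{V_i}(y\tau(\alpha))$. It vanishes on B_i, because S(Q) ⊂ S(P). It does not vanish on εEnd(V_i). So the intersection is zero, and B_i is the graph of a derivation of End(V_i).

All such derivations are inner. Hence there is ξ ∈ M_r(ℂ) with

$$v(x)=\xi-\mathrm{Ad}_x\xi\qquad(x\in\langle Q\rangle).$$

Applying an H-equivariant projection M_r(ℂ) → 𝔥, we may assume ξ ∈ 𝔥. The expression v(x) − ξ + Ad_xξ is a linear function of the matrix σ(x). Since Q is full, it vanishes for all x ∈ F. ∎

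## 4. Zariski closures

In this section ρ₀ has Zariski-dense image in H. Let 𝒩 be the set of connected closed normal subgroups N of H with N ≠ H°. This set is countable, since each N is a product of simple factors of H° and a central subtorus of H°. Write 𝔫 for the Lie algebra of N, and use a bar for reduction modulo N.

**Lemma 9.** *Let N ∈ 𝒩, and let Y ⊂ R_H be closed, irreducible and stable under conjugation by H°. Suppose Y contains two Zariski-dense representations that are not conjugate modulo N. Then T_ρY → H¹(π;𝔥/𝔫) is nonzero for all ρ in a dense open subset of Y.*

*Proof.* Let Y′ be the closure of the image of Y in Hom(π,H/N). On a dense open subset of Y, the differential of Y → Y′ is surjective. Suppose its image at one such point ρ consists of coboundaries. Then the H°-orbit of $\bar\rho$ has dimension dim Y′.

Zariski-dense representations have the smallest possible stabilizers. So their orbits in Y′ also have dimension dim Y′, and are open. Two open orbits in an irreducible variety coincide, contrary to the hypothesis. ∎

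**Lemma 10.** *For each N ∈ 𝒩, there is a twist no positive power of which fixes the conjugacy class of $\bar\rho_0$ in Hom(π,H/N).*

*Proof.* **Step 1: the Γ-orbit of this conjugacy class is infinite.** Choose a connected closed normal subgroup N′ of H with H° = NN′ and N∩N′ finite. By [BS, Lemme 5.11], there is a finite subgroup E of H meeting every component. Then H′ = N′E surjects onto H/N with finite kernel.

Since F is free, $\bar\rho_0$ lifts to a representation ρ′: F → H′ ⊂ GL_r(ℂ), and it has only finitely many such lifts. If the class of $\bar\rho_0$ had finite Γ-orbit, the class of ρ′ would therefore have finite orbit under the mapping class group of Σ°. By Theorem LL, ρ′ would have finite image. This is impossible because dim H/N > 0.

**Step 2: a spare handle of infinite order.** Let Y be an irreducible component, through ρ₀, of the Zariski closure of Γρ₀. That closure is H-invariant because Γ contains Inn(π). So Y is stable under H° and under a finite-index subgroup of Γ. By Step 1, Lemma 9 applies.

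Choose a very general ρ ∈ Y. We may assume that ρ ∈ $R_H^*$ and that Ad ρ(π) has the same span as Ad H, since these open conditions hold at ρ₀. Choose w ∈ T_ρY that is not a coboundary modulo 𝔫. Let L be an H-equivariant projection of 𝔥 with kernel 𝔫.

Use (4) with u = 0. Suppose 𝔱(x) ⊂ 𝔫 for every x ∈ S(P₀). Then (3) makes L∘w trace-trivial on S(P₀), contradicting Lemma 8. So there is a frame ((a,b),Q) such that $\bar\rho(b)$ has infinite order and

$$\operatorname{span}\mathrm{Ad}\,\rho(\langle Q\rangle)=\operatorname{span}\mathrm{Ad}\,H.\tag{6}$$

**Step 3: specialization to the orbit.** By Selberg's lemma, the orders of the torsion elements of the finitely generated linear group $\bar\rho_0(\pi)$ all divide some integer s ≥ 1. Condition (6) and the condition $\bar\rho(b)^s\ne1$ define a nonempty open subset of Y. This subset contains some ρ₁ ∈ Γρ₀. Since ρ₁ and ρ₀ have the same image, $\bar\rho_1(b)$ has infinite order.

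Suppose the k-th power of the twist a ↦ ab fixes the class of $\bar\rho_1$, with k ≥ 1. Then some h ∈ H/N centralizes $\bar\rho_1(\langle Q\rangle)$ and $\bar\rho_1(b)$, and satisfies

$$h\bar\rho_1(a)h^{-1}=\bar\rho_1(a)\bar\rho_1(b)^k.$$

By (6), the centralizer of $\bar\rho_1(\langle Q\rangle)$ has the same Lie algebra as the centre of H/N. So h^j is central for some j ≥ 1. This gives $\bar\rho_1(b)^{jk}=1$, a contradiction. A Γ-conjugate of this twist has the required property for ρ₀. ∎

**Proposition 11.** *Let Y ⊂ R_H be closed and irreducible, and suppose it contains ρ₀. If Y is stable under H° and under some positive power of every twist, then Y is the irreducible component of R_H through ρ₀.*

*Proof.* Take a very general ρ ∈ Y. We may assume that ρ is a smooth point of Y, lies in $R_H^*$, satisfies (3), and has span Ad ρ(π) = span Ad H.

By Lemmas 9 and 10, we may also assume that T_ρY → H¹(π;𝔥/𝔫) is nonzero for every N ∈ 𝒩. Since 𝒩 is countable, there is a single w ∈ T_ρY with nonzero image under all these maps.

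The space T_ρY contains the coboundaries. It also contains v_{b,X} for every handle (a,b) of a frame and every X ∈ 𝔱(b). Indeed, for some k ≥ 1, replacing ρ(a) by ρ(a)t stays in Y for all t ∈ ⟨ρ(b)^k⟩. It therefore stays in Y for all t in the Zariski closure of that group.

Let u ∈ Z¹ satisfy (X,u(b)) = 0 for all these pairs (b,X). We will show that u is a coboundary. Lemmas 5 and 6 then give T_ρY = T_ρR_H, which proves the proposition. Define fullness by (4), with this u and w.

**Step 1. If P is full and has at least m₀ + d handles, then ∑_{x∈S(P)} 𝔱(x) = 𝔥.**

Apply Lemma 4 to V = 𝔥 with V_x = 𝔱(x). We get a full Q with at least m₀ handles and S(Q) ⊂ S(P), such that 𝔫 = ∑_{x∈S(Q)} 𝔱(x) is ⟨Q⟩-invariant. By fullness, 𝔫 is H-invariant.

Thus 𝔫 is an ideal spanned by algebraic Lie subalgebras. It is therefore the Lie algebra of a connected closed normal subgroup N of H. Let L be an H-equivariant projection of 𝔥 with kernel 𝔫. By (3), L∘w is trace-trivial on S(Q). By Lemma 8 it is a coboundary. The choice of w forces N = H°.

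**Step 2. Constructing a loop whose holonomy moves in every direction.**

We construct frames (P_k,B_k,…,B₁), where P_k is full with g − k handles and each B_i = (x_i,y_i) is a handle. Start with P₀, and put

$$U_k=\sum_{i=1}^k \mathrm{Ad}_{x_k\cdots x_i}\,\mathfrak t(y_i),\qquad U_0=0 .$$

We maintain dim U_k ≥ k. Suppose U_k ≠ 𝔥. Then k ≤ d − 1, so P_k has at least m₀ + d handles by (5). By Step 1 and (1), P_k has a spare handle B_{k+1} = (x_{k+1},y_{k+1}) with 𝔱(y_{k+1}) ⊄ U_k. Write P_k ∼ (P_{k+1},B_{k+1}) with P_{k+1} full. Then

$$U_{k+1}=\mathrm{Ad}_{x_{k+1}}\big(\mathfrak t(y_{k+1})+U_k\big)$$

has larger dimension than U_k.

The process ends with U_k = 𝔥 for some k ≤ d, and P_k still has at least m₀ handles. Put α = x_k⋯x₁.

**Step 3. The cocycle u is a coboundary.**

Let x ∈ S(P_k). In the final frame, the twist cocycles of B₁,…,B_k vanish on ⟨P_k⟩. For X ∈ 𝔱(y_i) they lie in T_ρY and satisfy

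$$v_{y_i,X}(x\alpha)=\mathrm{Ad}_{x\,x_k\cdots x_i}X .$$

These values span Ad_x U_k = 𝔥. By Lemma 7, 𝔱(xα) = 𝔥^{xα}.

Within P_k, move a handle with first entry x to the right end. Now apply (M3) successively from the right. This shows that xα = x x_k⋯x₁ is the first entry of a handle of a frame. By (1), its inverse is a second entry.

The hypothesis on u therefore gives u(xα) ⊥ 𝔥^{xα}. Equivalently, u(xα) ∈ (1 − Ad_{xα})𝔥. So u is trace-trivial at xα for every x ∈ S(P_k), and Lemma 8 shows that u is a coboundary. ∎

*Proof of Theorem A.* The group H is reductive because ρ₀ is semisimple. The component Z is unique by Lemma 5.

The Zariski closure of Λρ₀ is H-invariant because Λ contains Inn(π). An irreducible component of it through ρ₀ is stable under H° and under a finite-index subgroup of Λ. By Proposition 11 this component is Z. So the closure contains ΛZ. Conversely, ΛZ is closed and contains Λρ₀. ∎

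## 5. Unitary representations

Let K ⊂ U(r) be compact, with Lie algebra 𝔨 and Zariski closure H. Then $R_K^*=R_K\cap R_H^*$. This set is semialgebraic, so it has finitely many connected components.

By Lemma 5, each component M lies in a unique irreducible component Z of R_H, and T_ρZ = T_ρM ⊗ ℂ for ρ ∈ M. Hence proper subvarieties of Z meet M in nowhere dense sets. By Baire's theorem, very general points of Z are dense in M.

### 5.1. Twist flows

Let (a,b) be a handle of a frame and φ a smooth real class function on K. Its gradient ∇φ(y) ∈ 𝔨 is fixed by Ad y. So

$$\rho(a)\mapsto\rho(a)\exp\big(t\nabla\varphi(\rho(b))\big),$$

with the other entries fixed, defines a flow on R_K. It commutes with conjugation. On $R_K^*/K$ it induces, up to sign, the Hamiltonian vector field of φ(ρ(b)). This is Goldman's theorem [G1], and it follows from (2) because the symplectic form is the Poincaré duality pairing. Thus the local flow on $R_K^*$ preserves Liouville measure.

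Let Ω_b ⊂ R_K be the set on which 𝔱(b) = 𝔥^b. It is invariant under the flow. For unitary ρ, the space 𝔱(b) is the complexified Lie algebra of the ordinary closure of ⟨ρ(b)⟩. Therefore

$$\exp\big(t\nabla\varphi(\rho(b))\big)\in\overline{\langle\rho(b)^k\rangle}\qquad(\rho\in\Omega_b,\ t\in\mathbb R,\ k\ge1).\tag{7}$$

Call the handle *good for M* if evaluation at b is a submersion M → K at some point. In that case evaluation Z → H is generically a submersion. By Lemma 7, M∖Ω_b then lies in countably many proper subvarieties of Z.

**Lemma 12.** *At every ρ ∈ M, the tangent space is spanned by the conjugation vector fields and the twist vector fields of handles that are good for M.*

*Proof.* We use Lemma 6. Let u be a 𝔨-valued cocycle with (∇φ(ρ(b)),u(b)) = 0 for all good handles and all φ. Define fullness by (4), with w = 0.

By Lemma 5, every spare handle of P₀ is good. Take for φ the real and imaginary parts of $y\mapsto\operatorname{tr}_{V_i}(y^{-1})$. This shows that u is trace-trivial at b⁻¹ for every spare handle (a,b), that is, on S(P₀). By Lemma 8, u is a coboundary over ℂ, and hence over ℝ. ∎

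### 5.2. Proof of Theorem B(1)

Let C ⊂ R_K be the closure of Λρ₀. It is K-invariant because Λ contains Inn(π).

**Step 1: C has nonempty interior in $R_K^*$.** Recall that *Nash* means real analytic and semialgebraic. Consider Nash maps f: U → R_K, with U a connected Nash manifold and f(U) ⊂ C. Let Y_f be the Zariski closure of f(U) in R_H. By analyticity, Y_f is irreducible and does not change when U is shrunk to a nonempty open subset.

Among the maps with ρ₀ ∈ Y_f, choose one maximizing dim Y_f. The constant map shows that such maps exist. Applying maximality to (k,s) ↦ kf(s)k⁻¹ on K°×U shows that Y_f is stable under K°, and hence under H°.

Let (a,b) be a handle of a frame. After shrinking U, we can write

$$f(s)(b)=\sum_{j=1}^m\lambda_j(s)p_j(s),$$

where the distinct eigenvalues λ_j and the spectral projectors p_j are Nash functions. Let T be the smallest closed subgroup of U(1)^m containing every λ(s) = (λ₁(s),…,λ_m(s)). Each nontrivial character of T equals 1 at λ(s) only on a proper analytic subset of U. So λ(s) generates a dense subgroup of T for a dense set of s.

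For t ∈ T°, define f′(s,t) from f(s) by multiplying its value at a on the right by ∑t_j p_j(s). For s in the dense set above, f′(s,t) is a limit of images of f(s) under powers of the twist that lie in Λ. Hence f′(s,t) ∈ C for these s, and by continuity for all s. Maximality gives Y_{f′} = Y_f.

With e = [T:T°], the e-th power of the twist sends f(s) to f′(s,λ(s)^e). It therefore preserves Y_f. By Proposition 11, Y_f is the component Z through ρ₀.

The group K is a real form of H. So the dimension of the semialgebraic set f(U) equals the complex dimension of its Zariski closure Z. The part of f(U) outside $R_K^*$ lies in a proper subvariety of Z and has smaller dimension. Hence f(U) contains a nonempty open subset of some component M′ of $R_K^*$.

**Step 2: C contains M′.** Let O be the interior of C∩M′. Let Φ_t be a twist flow of a handle that is good for M′. By (7), Φ_t(O∩Ω_b) ⊂ C. Since O∩Ω_b is dense in O, we get Φ_t(O) ⊂ C. The set Φ_t(O) is open, so Φ_t(O)∩M′ ⊂ O.

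Thus O is invariant under these local flows, and also under K°. By Lemma 12 the orbits of these local flows in M′ are open. Since M′ is connected, O = M′.

Finally, M′ is open in R_K, so it meets Λρ₀. It is therefore a Λ-translate of M. This gives Λρ₀ ⊂ ΛM ⊂ C, and so $C=\Lambda\overline M$. ∎

### 5.3. Proof of Theorem B(2)

Let ν be an ergodic invariant probability measure. The closure of ρ(π) is a Λ-invariant Borel function of ρ, with values in the compact metric space of closed subgroups of U(r). So it is almost surely a fixed group K. The K-conjugacy classes of the ρ(c_j) are likewise almost surely constant. Hence ν is carried by the representations with dense image in one space R_K.

**Step 1: ν is K-invariant.** Disintegrate ν over R_K/K. Identify the conjugacy class of a typical ρ with K/Z(K). Inner automorphisms of π act on it as right translations by the dense subgroup ρ(π). So almost every conditional measure is Haar measure.

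**Step 2: proper subvarieties are null.** Choose a closed irreducible Z ⊂ R_H of least dimension with ν(Z) > 0. Its distinct translates under Λ×K° have equal measure and pairwise null intersections, so there are finitely many of them.

It follows that Z is stable under a finite-index subgroup of Λ and under K°, hence under H°. It also contains a Zariski-dense representation. By Proposition 11, Z is an irreducible component of R_H. Its proper closed subvarieties are null by minimality.

Choose a component M of $R_K^*$ in Z with ν(M) > 0. Then ν(M∖Ω_b) = 0 for every handle (a,b) that is good for M.

**Step 3: invariance under the flows.** Fix such a handle, and disintegrate ν over all frame coordinates other than ρ(a). Since Λ contains a power of the twist, the conditional measures are invariant under right translation by ρ(b)^k for some k ≥ 1. They are then invariant under the closed group it generates. By (7), the restriction of ν to Ω_b is invariant under the twist flows of this handle.

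Consequently,

$$\int_M Vf\,d\nu=0\qquad(f\in C_c^\infty(M))$$

for every vector field V in Lemma 12. These fields preserve Liouville measure and span the tangent space at every point. So the distributional density of ν with respect to Liouville measure has zero differential on M. It is therefore constant.

By invariance and ergodicity, ν is the normalized Liouville measure on ΛM. For ρ₀ we may take any point of M with dense image in K. ∎

## 6. Proof of Corollary C

**(1)** Let K = SU(r). Then $R_K^*$ is the set of irreducible representations. By Narasimhan–Seshadri and Mehta–Seshadri [NS, MS], for g ≥ 2 the space R_K/K is homeomorphic to an irreducible projective variety, in which the irreducible representations form a nonempty Zariski-open set. So $R_K^*$ is connected and dense. Theorem B(1) now shows that dense image implies dense orbit.

Conversely, suppose the orbit of [ρ₀] is dense. By compactness, every representation in R_K is conjugate into the closure of ρ₀(π). But R_K contains a representation with dense image. To construct one, choose a topologically generating pair for (a₁,b₁), and solve the surface relation using (a₂,b₂). This is possible because every element of SU(r) is a commutator. So ρ₀ has dense image.

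For the assertion about measures, lift the measure K-invariantly to R_K and apply Theorem B(2) to its ergodic components.

**(2)** The variety Hom(π,SL_r(ℂ)) is irreducible [RBC]. Apply Theorem A.

**(3)** Let Y be the subvariety. By Theorem A, every point of Y lies in a closed subvariety of the stated form that is contained in Y. There are only countably many subvarieties of that form, since there are countably many conjugacy classes of reductive subgroups. An irreducible complex variety is not a countable union of proper closed subvarieties, so one of them equals Y.

**(4)** Suppose the image is infinite, and apply Lemma 10 with N = 1. The curve of the resulting twist has holonomy of infinite order. ∎
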